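\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\vre}{\varepsilon}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Hf}{{\rm H}_f}
\newcommand{\NS}{{\rm N}_S}
\newcommand{\qS}{\mathfrak{q}_S}
\newcommand{\aS}{\mathfrak{a}_S}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Counting beyond the spectral gap]{Counting intrinsic Diophantine approximations\\ beyond the spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

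\begin{abstract}
We prove an asymptotic formula for the number of points of $\SL_n(\Z[S^{-1}])$ of height at most $\delta^{-\kappa}$ lying within distance $\delta$ of an arbitrary real point. For finite $S$ it holds when $\kappa>2+2/n$. For $n\ge3$ it was known when $\kappa>2n-2/n$, and it is false when $\kappa<2$. For arbitrary $S$ we obtain the exponent $2+O(1/n)$. For general simply connected groups and finite unramified $S$, we enlarge the known range whenever the automorphic representation is not tempered.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Counting intrinsic approximations}

Let ${\sf G}\subset\GL_\ell$ be a simply connected $\Q$-almost simple group of dimension $d$, and let $S$ be a set of primes such that ${\sf G}(\Q_p)$ is non-compact for some $p\in S$. The group $\Gamma_S={\sf G}(\Z[S^{-1}])$ is dense in $G_\infty={\sf G}(\R)$. It is a lattice in $G_\infty\times G_S$, where $G_S$ is the restricted product of the groups ${\sf G}(\Q_p)$, $p\in S$. We use the height $\Hf(g)=\prod_p\max(1,\|g\|_p)$, which for a rational matrix is the least common denominator of the entries. Let $B(x,\delta)$ denote the closed balls of a left-invariant Riemannian metric on $G_\infty$. Our subject is the counting function
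$$
\NS(x,\delta,h):=\big|\{r\in\Gamma_S\cap B(x,\delta):\ \Hf(r)\le h\}\big|.
$$
Normalise Haar measures $m_S$ on $G_S$ and $m_\infty$ on $G_\infty$ so that $\prod_{p\in S}{\sf G}(\Z_p)$ has measure one and $\Gamma_S$ has covolume one. Put $V_S(h):=m_S(\{g:\Hf(g)\le h\})$, and define the relative error $\mathcal D_S$ by
$$
\NS(x,\delta,h)=m_\infty\big(B(x,\delta)\big)\,V_S(h)\,\big(1+\mathcal D_S(x,\delta,h)\big).
$$
We call $\kappa$ a \emph{counting exponent} if $\mathcal D_S(x,\delta,h)\to0$ as $\delta\to0$, uniformly for $h\ge\delta^{-\kappa}$ and for $x$ in bounded sets.

Ghosh, Gorodnik and Nevo \cite[Theorem 1.2 and Corollary 1.3]{GGN21} proved that, for unramified $S$,
\begin{equation}\label{eq:ggn}
\mathcal D_S(x,\delta,h)\ll h^\vre\big(\delta^{-d}\,V_S(h)^{-1/\qS}\big)^{1/(d+1)}
\end{equation}
in the range where the right side is small. Here $\qS\ge2$ is the integrability exponent of the automorphic representation of $G_S$. Let $\aS$ be the growth exponent of the number of points of $\Gamma_S$ of height at most $h$ in a bounded set. Then $V_S(h)\gg h^{\aS-\vre}$ by \cite[Lemma 6.1]{GGN13}, so every
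$$
\kappa>\kappa_S:=\qS d/\aS
$$
is a counting exponent.

\subsection{The case of $\SL_n$}

The main example in \cite{GGN21} is $\SL_n$ in its standard embedding. For $n\ge3$ and finite $S$ one has $\aS=n(n-1)$ and $\qS=2(n-1)$, so that
$$
\kappa_S=2n-2/n.
$$
This value of $\qS$ is attained by Eisenstein series (see \cite{COU} and \cite[\S2]{JK}). Hence even the Ramanujan conjecture would not improve \eqref{eq:ggn}.

Smaller exponents are known for weaker questions. The \emph{existence} of an approximation at every point was proved by Harman \cite{Har} with exponent $4$, and by Sardari \cite{Sar} with exponent $3$ when $n=2$. Harman also found an obstruction at exponent $2$. Kamber and Varj\'u \cite{KV}, who review these results, showed that $2$ is the exact exponent in the analogous lifting problem for $\SL_n(\Z/q\Z)$. For \emph{almost every} pair of points of the symmetric space, the optimal exponent was found by Jana and Kamber \cite{JK} and by Assing and Jana \cite{AJ}. See \cite{GN,FGN} for further almost sure results. We know of no improvement of $\kappa_S$ for the asymptotic count at every point when $n\ge3$.

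\subsection{Main results}

{\bf Conventions.} Throughout, $x$ lies in a fixed bounded subset of $G_\infty$, $h\ge2$, and $\delta$ is smaller than a suitable constant. Implied constants may depend on this subset, on ${\sf G}$, $S$ and the metric, and on $\vre>0$, whose value may change from line to line.

\begin{thm}\label{th:finite}
Let ${\sf G}=\SL_n$ with $n\ge2$, and let $S$ be finite. Put $\gamma_2=1/4$, and $\gamma_n=2/(n+3)$ for $n\ge3$. If $\delta^{n+1}h^{n/2}\ge1$, then
$$
\mathcal D_S(x,\delta,h)\ll h^\vre\big(\delta^{n+1}h^{n/2}\big)^{-\gamma_n}.
$$
In particular, every $\kappa>2+2/n$ is a counting exponent.
\end{thm}

The resulting range is $\delta\ge V_S(h)^{-1/(2d)+\vre}$. This is the range that \eqref{eq:ggn} would give if $\qS$ were equal to $2$. With a slightly larger exponent we can allow any set of denominators, and in particular count all rational points.

\begin{thm}\label{th:all}
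Let ${\sf G}=\SL_n$ with $n\ge3$, and let $S$ be any non-empty set of primes. If $\delta^{n+1}h^{n/2-3/5}\ge1$, then
$$
\mathcal D_S(x,\delta,h)\ll h^\vre\big(\delta^{n+1}h^{n/2-3/5}\big)^{-2/(n+3)}.
$$
In particular, every $\kappa>2(n+1)/(n-6/5)$ is a counting exponent.
\end{thm}

Both exponents are within $O(1/n)$ of the best possible one, by the following form of Harman's obstruction.

\begin{prop}\label{p:holes}
Let ${\sf G}=\SL_n$ with $n\ge2$, let $S$ be non-empty, and let $\kappa<2$. For a residual set of $x\in\SL_n(\R)$ there are arbitrarily small $\delta$ with $\NS(x,\delta,\delta^{-\kappa})=0$.
\end{prop}

For general groups we obtain a smaller gain, which is positive whenever $\qS>2$. Choose $b\ge1$ such that $\Hf(g^{-1})\ll\Hf(g)^b$ on $G_S$. One can always take $b=\ell-1$, and one can take $b=1$ if the embedding is self-dual.

\begin{thm}\label{th:general}
Let $S$ be finite, and suppose that ${\sf G}(\Z_p)$ is hyperspecial for all $p\in S$. Put
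$$
\kappa_S':=\kappa_S-\frac{\qS-2}{b+1}.
$$
If $\delta^{\kappa_S'}h\ge1$, then
$$
\mathcal D_S(x,\delta,h)\ll h^\vre\big(\delta^{\kappa_S'}h\big)^{-2\aS/(\qS(d+2))}.
$$
In particular, every $\kappa>\kappa_S'$ is a counting exponent.
\end{thm}

\begin{rem}
We expect every $\kappa>2$ to be a counting exponent for $\SL_n$. We do not prove this, and the interval $2\le\kappa\le2+2/n$ remains undecided even for finite $S$. Nor do we prove that $\qS$ can be replaced by $2$ for general ${\sf G}$.
\end{rem}

\subsection{Examples}

For $\SL_3(\Z[1/p])$ the exponent drops from $16/3$ to $8/3$, and for $\SL_{10}(\Z[1/p])$ it drops from $19.8$ to $2.2$. For $\SL_2(\Z[1/p])$ we obtain unconditionally the estimate that \eqref{eq:ggn} gives under the Ramanujan conjecture.

For arbitrary $S$ one has $\qS\ge2(n-1)$ and $\aS\le n^2-n+1$, so Theorem~\ref{th:all} improves on $\kappa_S$ for all $n\ge3$. For $\SL_{10}(\Q)$ it gives $2.5$, whereas $\kappa_S>19$. For symplectic groups in their standard embedding, Theorem~\ref{th:general} lowers the exponent by $\qS/2-1$.

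\subsection{Method of proof}

The smoothed count is a matrix coefficient of a Hecke operator between two functions supported on small balls. In \cite{GGN21} it is bounded by the operator norm. We show that such functions have little spectral mass where the Hecke eigenvalues are large. The principle that a density estimate can replace temperedness, and can be deduced from a lattice point bound, is due to Sarnak and Xue \cite{SX}. It is applied to almost sure approximation in \cite{JK,AJ,FGN}. The density theorem of \cite{AJ} counts cuspidal representations. We need a local estimate for the entire spectrum, continuous and non-spherical parts included, and we prove it by counting matrices.

The count is carried out in Section~\ref{sec:count}, one characteristic polynomial at a time. (For the corresponding problem for integral matrices see \cite{HOS,BGS,Hab}.) We unfold with respect to a cyclic vector, as in the trace formula of Jacquet and Zagier \cite{JZ}. This leads to a sum over lattices akin to the zeta functions of orders in \cite{Yun}. Singular matrices are restricted to their images, in the spirit of the count of nilpotent endomorphisms in \cite{Sch}. Other multiple eigenspaces are removed by perturbations of rank one. The main results are deduced in Section~\ref{sec:finish}.

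\section{Counting rational matrices near the identity}\label{sec:count}

We write $\|\cdot\|$ for the Euclidean operator norm, $\chi_Y$ for the characteristic polynomial of $Y$, and $|\Lambda|$ for the covolume of a lattice. The number $\nu_m(N)$ of sublattices of index $N$ in $\Z^m$ equals $\sum_{N_1\cdots N_m=N}\prod_iN_i^{i-1}$. Thus $\nu_m(N)\ll N^{m-1+\vre}$ and $\sum_{N\le Z}\nu_m(N)\ll Z^m$.

\begin{thm}\label{th:count}
Let $n\ge2$ and $C\ge1$. The number of pairs $(L,Y)$, where $L\subset\Z^n$ has index $N$ and $Y\in\Mat_n(\R)$ satisfies
$$
YL\subset\Z^n,\qquad \|Y\|\le CN^{-1/(n+1)},\qquad \det(1+Y)=1,
$$
is $O_{n,C,\vre}(N^{n-1+\vre})$.
\end{thm}

We begin with the arithmetic part of the proof. Let $P\in\Q[t]$ be monic of degree $m$, and identify $V=\Q[t]/(P)$ with $\Q^m$ through the basis $1,t,\dots,t^{m-1}$. A pair of lattices $L\subset\Lambda$ in $V$ is \emph{admissible} if
$$
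[\Lambda:L]=N,\qquad 1\in\Lambda,\qquad tL\subset\Lambda.
$$

\begin{lem}\label{l:lattices}
Every admissible pair satisfies $|\Lambda|\le N^{m-1}$. For $Z\ge2$, the sum of $|\Lambda|$ over the admissible pairs with $|\Lambda|\ge1/Z$ is $O_{m,\vre}(N^{m-1}(NZ)^\vre)$, uniformly in $P$.
\end{lem}

\begin{proof}
Let $V_j\subset V$ consist of the polynomials of degree less than $j$. Let $\alpha_j\Z$ and $N_j\alpha_j\Z$, with $\alpha_j,N_j>0$, be the groups of coefficients of $t^{j-1}$ in $\Lambda\cap V_j$ and in $L\cap V_j$. Then $N_1\cdots N_m=N$. By admissibility there are positive integers $c_0,\dots,c_{m-1}$ with
$$
1=c_0\alpha_1,\qquad N_j\alpha_j=c_j\alpha_{j+1}\quad(1\le j<m).
$$
Hence
\begin{equation}\label{eq:covol}
|\Lambda|=\alpha_1\cdots\alpha_m=c_0^{-m}\prod_{j=1}^{m-1}(N_j/c_j)^{m-j}.
\end{equation}
This proves the first claim. It also shows that all $c_j\le N^{m-1}Z$ when $|\Lambda|\ge1/Z$.

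Fix the numbers $N_j$ and $c_j$. Let $L^j\subset\Lambda^j$ be the images of $L\subset\Lambda$ in $V/V_j$. The pair $(L^{m-1},\Lambda^{m-1})$ is determined. For $1\le j<m$ we bound the number of choices of $(L^{j-1},\Lambda^{j-1})$ when $(L^j,\Lambda^j)$ is given.

Choose polynomials $g_{j+1},\dots,g_m$ representing a basis of $L^j$, with $g_{j+1}=N_{j+1}\alpha_{j+1}t^j$. Then $L^{j-1}$ is generated by $N_j\alpha_jt^{j-1}$ and by elements $g_i+z_it^{j-1}$, where $z_i$ matters only modulo $N_j\alpha_j$. Multiplication by $t$ must carry $L^{j-1}$ into $\Lambda^j$, so
$$
tg_i+z_it^j\in\Lambda^j.
$$
This determines $z_i$ modulo $\alpha_{j+1}$, and leaves at most $c_j$ choices for each $z_i$.

There is a further constraint at each prime $p\mid c_j$ with $p\nmid N$. After localising at $p$ we have $L=\Lambda$. So $P$ is $p$-integral and $t$ acts on $\Lambda/p\Lambda$. Since $p\mid c_j$, this action preserves the image of $\Lambda\cap V_j$. It therefore induces an endomorphism of $\Lambda^j/p\Lambda^j$, given by $g_i\mapsto tg_i+z_it^j$. The characteristic polynomial of this endomorphism divides $P$ modulo $p$, so its trace has at most $2^m$ possible values. Adding $\alpha_{j+1}$ to $z_i$ adds $N_{j+1}^{-1}g_{j+1}$ to the image of $g_i$. This changes the trace by the unit $N_{j+1}^{-1}$ if $i=j+1$, and leaves it unchanged otherwise. By the Chinese remainder theorem there are at most $c_j^{m-j}w(c_j)$ choices of $L^{j-1}$, where
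$$
w(c):=\prod_{p\mid c,\ p\nmid N}\frac{2^m}{p}.
$$

Given $L^{j-1}$, the lattice $\Lambda^{j-1}$ is described by a homomorphism $\Lambda^j\to\Q/\alpha_j\Z$ whose restriction to $L^j$ is prescribed. There are $[\Lambda^j:L^j]=N_{j+1}\cdots N_m$ of these.

Altogether there are at most $\prod_{j=1}^mN_j^{j-1}\prod_{j=1}^{m-1}c_j^{m-j}w(c_j)$ pairs with the given invariants. By \eqref{eq:covol} they contribute at most
$$
N^{m-1}c_0^{-m}\,w(c_1)\cdots w(c_{m-1})
$$
to the sum. There are $O(N^\vre)$ choices of the $N_j$, and
$$
\sum_{c\le Z'}w(c)\le Z'^{\,\vre}\prod_{p\mid N}(1-p^{-\vre})^{-1}\prod_p\Big(1+\frac{2^m}{p(p^\vre-1)}\Big)\ll(NZ')^\vre.
$$
Taking $Z'=N^{m-1}Z$ finishes the proof.
\end{proof}

Next we average over lattices. Let $d\Lambda$ be the invariant measure on the space $\GL_m(\R)/\GL_m(\Z)$ of all lattices in $\R^m$. We shall use the following mean value bound. If $k\le m$ and $\Omega\subset(\R^m)^k$ is a Borel set, then
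\begin{equation}\label{eq:siegel}
\int_{Z\le|\Lambda|\le2Z}\big|\{\text{linearly independent tuples in }\Lambda^k\cap\Omega\}\big|\,d\Lambda\ll Z^{-k}\vol(\Omega).
\end{equation}
For $k<m$ this follows from the formula of Siegel and Rogers \cite{Si,Ro}, according to which the mean over unimodular lattices is $\vol(\Omega)$. For $k=m$, an independent tuple is a basis $g$ of a sublattice of some index $j$. So the left side is at most a constant times $\int_\Omega|\det g|^{-m}\sum_{j\le|\det g|/Z}\nu_m(j)\,d\vol(g)$, which gives \eqref{eq:siegel} again.

Call a lattice \emph{$T$-balanced} if all its successive minima lie in $[1/T,T]$. Call a matrix \emph{tame} if each of its non-zero complex eigenvalues has a one-dimensional eigenspace. Fix $0<\delta\le1$. Let $I_m(N,P,T)$ be the integral, over the $T$-balanced lattices $\Lambda\subset\R^m$, of the number of pairs $(L,Y)$ such that $L\subset\Lambda$ has index $N$ and $Y$ is tame with
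$$
YL\subset\Lambda,\qquad\|Y\|\le\delta,\qquad\chi_Y=P.
$$

\begin{prop}\label{p:class}
Suppose that $P$ has $k$ non-zero roots, counted with multiplicity, and put $e(m,k):=\sum_{j=1}^k(m-j)$. Then for $T\ge2$,
$$
I_m(N,P,T)\ll_{m,\vre}(NT)^\vre N^{m-1}\delta^{e(m,k)}.
$$
\end{prop}

\begin{proof}
We use induction on $m$.

\emph{Case 1: $k=m$.} Every eigenspace of $Y$ is a line. So the vectors which are not cyclic for $Y$ lie in at most $m$ proper subspaces. Let $R=C_0T$, with $C_0$ a large constant. The ball of radius $R$ contains $\asymp R^m/|\Lambda|$ points of $\Lambda$. A proper subspace contains a proportion $O(1/C_0)$ of them, as one sees by translating it by multiples of a lattice vector of length at most $T$ lying outside it. Thus there are $\gg R^m/|\Lambda|$ cyclic vectors $v\in\Lambda$ with $|v|\le R$.

For such a vector put $g=(v,Yv,\dots,Y^{m-1}v)\in\GL_m(\R)$. Then $Y=gC_Pg^{-1}$, where $C_P$ is the matrix of multiplication by $t$ on $V$. Moreover $(L,\Lambda)=(gL_0,g\Lambda_0)$ for an admissible pair $(L_0,\Lambda_0)$. Unfolding the integral gives
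\begin{equation}\label{eq:unfold}
I_m(N,P,T)\ll R^{-m}\sum_{(L_0,\Lambda_0)}|\Lambda_0|\int|\det g|\,dg.
\end{equation}
Here $dg$ is Haar measure, and $g$ is subject to three conditions: its first column has length at most $R$, $\|gC_Pg^{-1}\|\le\delta$, and $g\Lambda_0$ is $T$-balanced. These imply $|\det g|\le R^m$ and $|\det g|\,|\Lambda_0|\gg T^{-m}$. Therefore $|\Lambda_0|\gg T^{-2m}$, and $|\det g|\gg T^{-m}N^{1-m}$ by Lemma~\ref{l:lattices}.

Write $g=oau$, with $o$ orthogonal, $a=\operatorname{diag}(a_1,\dots,a_m)$ positive, and $u$ upper unipotent. Then $dg=\prod_{i<j}(a_i/a_j)\,do\,d^\times a\,du$. The matrix $H=uC_Pu^{-1}$ has ones on the subdiagonal and zeros below it, and the norm condition gives
$$
|H_{ij}|\le\delta a_j/a_i.
$$
In particular $a_m\le\dots\le a_1\le R$. So each $\log a_j$ lies in an interval of length $O(\log NT)$.

For $2\le i\le j\le m$, the $(i,j)$ entry of the identity $Hu=uC_P$ reads
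$$
u_{i-1,j}+H_{ij}+\sum_{i\le l<j}H_{il}u_{lj}=(uC_P)_{ij},
$$
and the right side involves only the $i$th row of $u$. Working upwards from the last row, we see that $u\mapsto(H_{ij})_{2\le i\le j\le m}$ is a triangular change of variables with Jacobian $\pm1$. For fixed $a$, the integral over $u$ in \eqref{eq:unfold} is therefore
$$
\ll a_1\cdots a_m\prod_{i<j}\frac{a_i}{a_j}\prod_{2\le i\le j\le m}\frac{\delta a_j}{a_i}=a_1^m\,\delta^{m(m-1)/2}\le R^m\delta^{e(m,m)}.
$$
Integrating over $a$ and applying Lemma~\ref{l:lattices} settles this case.

\emph{Case 2: $k<m$.} Now $Y$ has rank $r$ with $k\le r<m$. If $r=0$, then $k=0$ and the contribution is $O(\nu_m(N)\log T)$. Let $r\ge1$ and $s=m-r$. We sum over the image of $Y$, which is a $\Lambda$-rational subspace, and rotate it to $\R^r\times\{0\}$. Then
$$
\Lambda=\{(w,l):\ l\in\Lambda'',\ w\in\theta(l)\},
$$
where $\Lambda'\subset\R^r$ and $\Lambda''\subset\R^s$ are lattices and $\theta\in\Hom(\Lambda'',\R^r/\Lambda')$. By the Iwasawa decomposition, the sum over subspaces turns $d\Lambda$ into a constant multiple of
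\begin{equation}\label{eq:parabolic}
|\Lambda'|^s\,|\Lambda''|^{-r}\,d\theta\,d\Lambda'\,d\Lambda'',
\end{equation}
with $d\theta$ the Haar probability measure. Since $NY\Lambda\subset\Lambda'$, the lattice $\Lambda'$ is $NT$-balanced. Consequently $\log|\Lambda''|=O(\log NT)$.

In the same way $L$ is described by sublattices $L'\subset\Lambda'$ and $L''\subset\Lambda''$, of indices $N'$ and $N''$ with $N'N''=N$, together with a lift $\vartheta\in\Hom(L'',\R^r/L')$ of $\theta|_{L''}$. Summing over the lifts turns $d\theta$ into $N'^{\,s}\,d\vartheta$. Summing over $L''$ turns $d\Lambda''$ into $\nu_s(N'')\,dL''$.

Write $Y(w,l)=(Y'w+yl,0)$. Then $Y'$ is tame, $\chi_{Y'}=P/t^s$, and $\|Y'\|,\|y\|\le\delta$. The condition $YL\subset\Lambda$ means that
$$
Y'L'\subset\Lambda'\qquad\text{and}\qquad y|_{L''}\equiv-Y'\vartheta\pmod{\Lambda'}.
$$
Fix $\Lambda'$, $L'$ and $Y'$. Let $U=Y'\R^r$ have codimension $c$ in $\R^r$, and let $\bar\Lambda$ be the projection of $\Lambda'$ to $U^\perp$. Split $y=y_0+y_1$ into components with values in $U$ and in $U^\perp$. Then $y_1\in\Hom(L'',\bar\Lambda)$. Also $y_1$ has rank $c$, because $Y$ has rank $r$.

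The element $Y'\vartheta$ is uniformly distributed in $\Hom(L'',U/(U\cap\Lambda'))$. Hence, for each $y_1$, the mean over $\vartheta$ of the number of possible $y_0$ is
$$
\ll\delta^{(r-c)s}\,|U\cap\Lambda'|^{-s}\,|L''|^{r-c}.
$$
In a basis of $\bar\Lambda$, the map $y_1$ is a linearly independent $c$-tuple in the dual lattice of $L''$, lying in a set of volume $O(\delta^{cs}|\bar\Lambda|^{-s})$. By \eqref{eq:siegel}, the number of $y_1$ has integral $O(\delta^{cs}|\bar\Lambda|^{-s}Z^c)$ over $Z\le|L''|\le2Z$. So on this range the number of $y$ has integral $O(\delta^{rs}|\Lambda'|^{-s}Z^r)$.

The density in \eqref{eq:parabolic} is $\asymp|\Lambda'|^s(N''/Z)^r$ on the same range, so the covolumes cancel. There are $O(\log NT)$ dyadic ranges. The matrices of rank $r$ therefore contribute
$$
\ll\log(NT)\sum_{N'N''=N}N'^{\,s}\,\nu_s(N'')\,N''^{\,r}\,\delta^{rs}\,I_r(N',P/t^s,NT).
$$
By induction this is $\ll(NT)^\vre N^{m-1}\delta^{rs+e(r,k)}$. Finally $rs+e(r,k)\ge ks+e(r,k)=e(m,k)$.
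\end{proof}

The remaining matrices will be reduced to tame ones.

\begin{lem}\label{l:perturb}
Suppose that $Y\in\Mat_n(\Q)$ is not tame. Then there are a non-singular $A\in\Mat_n(\Z)$ with $\|A\|\ll_n1$ and a monic irreducible $Q\in\Q[t]$, $Q\ne t$, such that $AY$ is tame, $Q^2\mid\chi_Y$ and $Q\mid\chi_{AY}$.
\end{lem}

\begin{proof}
Among the non-zero eigenvalues choose $\mu$ with an eigenspace of maximal dimension $f\ge2$, and let $Q$ be its minimal polynomial. The grid $\{1,\dots,n+1\}^n$ is not covered by $n$ proper subspaces of $\mathbb C^n$. So it contains vectors $u,v$ such that, for every non-zero eigenvalue $\lambda$, the vector $u$ is not in the image of $Y-\lambda$ and $v^{\sf T}$ does not vanish on $\ker(Y-\lambda)$.

The matrix $1+uv^{\sf T}$ is non-singular since $v^{\sf T}u>0$. Put $Y_1=(1+uv^{\sf T})Y$. For each non-zero eigenvalue $\lambda$ of $Y$ we have $\ker(Y_1-\lambda)=\ker(Y-\lambda)\cap\ker v^{\sf T}$, so the dimension drops by exactly one. An eigenvalue of $Y_1$ which is not an eigenvalue of $Y$ has a one-dimensional eigenspace, because $Y_1-Y$ has rank one. After $f-1$ such steps the matrix is tame and still has the eigenvalue $\mu$.
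\end{proof}

\begin{proof}[Proof of Theorem \ref{th:count}]
Put $K=N^{1/(n+1)}$. We may assume that $K$ is large. If $\|g\|,\|g^{-1}\|\le2$, then $g\Z^n$ is $2$-balanced, and $(L,Y)\mapsto(gL,gYg^{-1})$ carries pairs for $\Z^n$ to pairs for $g\Z^n$. So Proposition~\ref{p:class} shows that, for each $P$ with $k$ non-zero roots, there are
\begin{equation}\label{eq:perP}
\ll N^{n-1+\vre}K^{-e(n,k)}
\end{equation}
pairs $(L,Y)$ with $Y$ tame, $YL\subset\Z^n$, $\|Y\|\ll1/K$ and $\chi_Y=P$.

If $L=M\Z^n$ with $\det M=N$, then $N\chi_Y=\det(tM-YM)\in\Z[t]$. Thus the coefficient of $t^{n-j}$ in $\chi_Y$ lies in $N^{-1}\Z$ and is $O(K^{-j})$.

Suppose first that $Y$ is tame. The condition $\det(1+Y)=1$ determines the coefficient of $t^{n-1}$ from the others. So the number of possible $P$ with $k$ non-zero roots is
$$
\ll\prod_{j=2}^kK^{n+1-j}\le K^{e(n,k)},
$$
and \eqref{eq:perP} gives the required bound.

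Now suppose that $Y$ is not tame, and take $A$ and $Q$ from Lemma~\ref{l:perturb}. There are $O(1)$ choices of $A$, and $(L,AY)$ is one of the pairs counted in \eqref{eq:perP}. It suffices to show that there are $O(N^\vre K^{e(n,k)})$ possibilities for $\chi_{AY}$ with $k$ non-zero roots.

Write $\chi_{AY}=t^{n-k}QQ'$. Let $s=\deg Q$, and let $D$ be the common denominator of the coefficients of $Q$. By Gauss's lemma, $D^2\mid N$ and $(N/D)Q'\in\Z[t]$. Hence $D$ takes $O(N^\vre)$ values, and $D\le K^n$. Since $DQ(0)$ is a non-zero integer, we also have $D\gg K^s$. For given $D$ the number of pairs $(Q,Q')$ is
$$
\ll\prod_{j=1}^sDK^{-j}\,\prod_{j=1}^{k-s}\big(1+K^{n+1-j}/D\big).
$$
If $k=s$, this is at most $K^{e(n,k)}$. If $k>s$, the two factors with $j=1$ have product $O(K^{n-1})$. The other factors are at most $K^{n-j}$ in the first product, and are $O(K^{n+1-s-j})$ in the second. The total is $O(K^{e(n,k-1)})$, which is sufficient.
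\end{proof}

\section{Proof of the main results}\label{sec:finish}

\subsection{Smoothing}

Write $B_\delta=B(e,\delta)$. Then $B(x,\delta)=xB_\delta$, $B_\delta^{-1}=B_\delta$ and $B_\delta B_\eta\subset B_{\delta+\eta}$. Let $\phi_{x,\delta}$ be the indicator function of $B(x,\delta)$ divided by its measure, and put
$$
f_{x,\delta,\eta}(r):=\int_{G_\infty}\phi_{x,\delta}(rg)\,\phi_{e,\eta}(g)\,dm_\infty(g).
$$
For $\eta=u\delta$ with $0<u\le1/2$ we have
$$
m_\infty(B_{\delta-\eta})\,f_{x,\delta-\eta,\eta}\le1_{B(x,\delta)}\le m_\infty(B_{\delta+\eta})\,f_{x,\delta+\eta,\eta}.
$$
Also $m_\infty(B_{\delta\pm\eta})=m_\infty(B_\delta)(1+O(u))$, see \cite[Lemma 2.1]{GGN21}. Consequently
\begin{equation}\label{eq:smooth}
\mathcal D_S(x,\delta,h)\ll u+\max_\pm\bigg|\frac1{V_S(h)}\sum_{r\in\Gamma_S,\ \Hf(r)\le h}f_{x,\delta\pm\eta,\eta}(r)-1\bigg|.
\end{equation}

\subsection{A density estimate for $\SL_n$}

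Let $\Gamma=\SL_n(\Z)$ and $X=\Gamma\backslash\SL_n(\R)$, which has volume one. Let $\mathcal M_N$ be the set of integral matrices of determinant $N$. The Hecke operators on $L^2(X)$ are
$$
T_NF(g)=\sum_{M\in\Gamma\backslash\mathcal M_N}F(N^{-1/n}Mg).
$$
On constants $T_N$ acts by $\nu_n(N)$. We use the following description of the orthogonal complement $L^2_0(X)$, which combines Langlands' spectral decomposition \cite{MW95} with the classification of the residual spectrum \cite{MW89}.

The space $L^2_0(X)$ is a direct integral of representations $\pi$ on which $T_N$ acts by a scalar $N^{(n-1)/2}\lambda_\pi(N)$. The function $\lambda_\pi$ is multiplicative, and
\begin{equation}\label{eq:euler}
\sum_{k\ge0}\lambda_\pi(p^k)z^k=\prod_{i=1}^n(1-\alpha_{p,i}z)^{-1}.
\end{equation}
Attached to $\pi$ are a decomposition $n=\sum_ir_im_i$, with all $m_i<n$, and unitary cuspidal representations $\tau_i$ of $\GL_{r_i}$, unramified at every prime. The parameters in \eqref{eq:euler} are the numbers $\beta p^{(m_i+1)/2-l}$, where $1\le l\le m_i$ and $\beta$ runs over the Satake parameters of $\tau_i$ at $p$. For each $i$ the product of the $|\beta|$ is one. By \cite{LRS}, $|\beta|\le p^{\theta(r_i)}$, where $\theta(r)=\frac12-\frac1{r^2+1}$.

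Define $j_p(\pi)$ and $j(\pi)$ by
$$
\max_i|\alpha_{p,i}|=p^{(n-1-j_p(\pi))/2},\qquad j(\pi)=n-\max_im_i\in\{1,\dots,n-1\}.
$$
Then $\min_i\big(n-m_i-2\theta(r_i)\big)\le j_p(\pi)\le j(\pi)$. We have $\theta(1)=0$. If $r_i=r\ge2$, then $n-m_i\ge n(r-1)/r$, so that
$$
\frac{2\theta(r)}{n-m_i}\le\frac{r(r+1)}{n(r^2+1)}\le\frac6{5n}.
$$
In this case also $n-m_i\ge2$ when $n\ge3$. Hence, for every prime $p$,
\begin{equation}\label{eq:j}
\Big(1-\frac6{5n}\Big)j(\pi)\le j_p(\pi)\le j(\pi),\qquad\text{and}\quad j_p(\pi)\ge1\ \text{ if }n\ge3.
\end{equation}

Put $F_{x,\delta}(g)=\sum_{\gamma\in\Gamma}\phi_{x,\delta}(\gamma g)$. For a measurable set $\Pi$ of representations, let $\mu_{x,\delta}(\Pi)$ be the squared norm of the projection of $F_{x,\delta}$ to the corresponding part of $L^2_0(X)$.

\begin{prop}\label{p:density}
For every prime $p$ and every $j\in[0,n-1]$,
$$
\mu_{x,\delta}\big(\{\pi:\ j_p(\pi)\le j\}\big)\ll_p\delta^{-(n+1)j-\vre}.
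$$
\end{prop}

\begin{proof}
Unfolding gives
$$
\|T_NF_{x,\delta}\|^2=\sum_{M\in\mathcal M_N/\Gamma}\ \sum_{M'\in\mathcal M_N}\int\phi_{x,\delta}(g)\,\phi_{x,\delta}(M'M^{-1}g)\,dm_\infty(g).
$$
Each integral is $O(\delta^{-d})$, and it vanishes unless $Y=M'M^{-1}-1$ has norm $O(\delta)$. The pair $(M\Z^n,Y)$ determines the term. If $N\le\delta^{-(n+1)}$, this pair is counted in Theorem~\ref{th:count}. Therefore
\begin{equation}\label{eq:second}
\int|\lambda_\pi(N)|^2\,d\mu_{x,\delta}(\pi)\ll\delta^{-d-\vre}\qquad\text{for }N\le\delta^{-(n+1)}.
\end{equation}

Multiply \eqref{eq:euler} by $\prod_{i\ne l}(1-\alpha_{p,i}z)$, a polynomial with coefficients $O_p(1)$, and compare the coefficients of $z^k$. This gives
$$
|\alpha_{p,l}|^k\ll_p\sum_{0\le i\le\min(k,n-1)}|\lambda_\pi(p^{k-i})|\qquad\text{for every }l.
$$
Take the largest $k$ with $p^k\le\delta^{-(n+1)}$. If $j_p(\pi)\le j$, then $\max_l|\alpha_{p,l}|^{2k}\gg_p\delta^{-(n+1)(n-1-j)}$. The claim now follows from \eqref{eq:second}, since $d=(n+1)(n-1)$.
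\end{proof}

\subsection{Counting in $\SL_n$}

\begin{proof}[Proof of Theorems \ref{th:finite} and \ref{th:all}]
For Theorem~\ref{th:finite} put $\xi=1$, and put $j_0=1$ if $n\ge3$ and $j_0=2/5$ if $n=2$. For Theorem~\ref{th:all} put $\xi=1-6/(5n)$ and $j_0=1$. Write $f=f_{x,\delta,\eta}$. We claim that, if all prime factors of $N$ lie in $S$, then
\begin{equation}\label{eq:oneN}
\sum_{M\in\mathcal M_N}f(N^{-1/n}M)-\nu_n(N)\ll\Big(\frac N{\delta\eta}\Big)^{\vre}N^{n-1}\max_{j_0\le j\le n-1}\big((\delta\eta)^{n+1}N^{\xi}\big)^{-j/2}.
\end{equation}
The sum equals $\langle T_NF_{x,\delta},F_{e,\eta}\rangle$, and the constant functions contribute $\nu_n(N)$. By the Cauchy--Schwarz inequality, a set $\Pi$ of representations contributes at most
$$
N^{(n-1)/2}\,\sup_{\pi\in\Pi}|\lambda_\pi(N)|\,\big(\mu_{x,\delta}(\Pi)\,\mu_{e,\eta}(\Pi)\big)^{1/2}.
$$
By \eqref{eq:euler}, $|\lambda_\pi(N)|\ll N^{(n-1-j)/2+\vre}$ whenever $j_p(\pi)\ge j$ for all $p\mid N$.

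For Theorem~\ref{th:finite}, the quantity $\min_{p\in S}j_p(\pi)$ lies in $[j_0,n-1]$ by \eqref{eq:j}. We divide this interval into pieces of length at most $\vre$, and bound the measure of each corresponding set $\Pi$ by applying Proposition~\ref{p:density} at the finitely many primes of $S$. This gives \eqref{eq:oneN}.

For Theorem~\ref{th:all}, we use the sets $\Pi=\{\pi:j(\pi)=j\}$ with $1\le j\le n-1$. By \eqref{eq:j}, on such a set $j_p(\pi)\ge\xi j$ for all $p$, while $j_2(\pi)\le j$. Proposition~\ref{p:density} at the single prime $2$ now gives \eqref{eq:oneN}.

Let $\mathcal Q$ be the set of positive integers $q\le h$ with all prime factors in $S$. The points of $\Gamma_S$ whose height divides $q$ are the matrices $M/q$ with $M\in\mathcal M_{q^n}$. The corresponding subset of $G_S$ has measure $\nu_n(q^n)$. The subset of height exactly $q$ has measure at least $q^{n(n-1)}$, as the Hermite normal forms with diagonal $(1,\dots,1,q^n)$ show. Fix $p\in S$. Multiplication by suitable powers of $p$ maps $\mathcal Q$ into $\mathcal Q\cap(h/p,h]$ with fibres of size $O(\log h)$. Hence
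$$
V_S(h)\gg|\mathcal Q|\,h^{n(n-1)}/\log h.
$$

We apply M\"obius inversion to pass from heights dividing $q$ to heights equal to $q$, and sum over $q\in\mathcal Q$. The right side of \eqref{eq:oneN} increases with $N$, so we may replace $N$ by $h^n$ there. Put $E=\delta^{-(n+1)}h^{-\xi n/2}$, so that $E\le1$ by hypothesis. For $u\ge h^{-O(1)}$, \eqref{eq:smooth} now gives
$$
\mathcal D_S(x,\delta,h)\ll u+h^\vre\max_{j_0\le j\le n-1}\big(Eu^{-(n+1)/2}\big)^j.
$$
Choose $u=\frac12E^\gamma$, where $\gamma=2j_0/(2+(n+1)j_0)$. Then $Eu^{-(n+1)/2}\ll E^{\gamma/j_0}\le1$, and so $\mathcal D_S(x,\delta,h)\ll h^\vre E^\gamma$. Finally, $\gamma=2/(n+3)$ when $j_0=1$, and $\gamma=1/4$ when $n=2$ and $j_0=2/5$.
\end{proof}

\begin{rem}
Under the Ramanujan conjecture $j_p(\pi)=j(\pi)$ for all $p$. The proof then gives the exponent $2+2/n$ for every $S$.
\end{rem}

\begin{proof}[Proof of Proposition \ref{p:holes}]
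Let $x_\tau=\operatorname{diag}(e^\tau,e^{-\tau},1,\dots,1)$, so that $\tr x_\tau=n+\tau^2+O(\tau^4)$. The trace on $\SL_n(\R)$ has a critical point at the identity. It therefore varies by $O(c\tau^2)$ on $B(x_\tau,c\tau)$ for $c\le1$. Fix $c$ small. For small $\tau$, every rational $r$ in this ball satisfies $0<\tr r-n<2\tau^2$, and hence $\Hf(r)>\tau^{-2}/2$.

The height is submultiplicative. So for $r_0\in\Gamma_S$, the rational points of $B(r_0x_\tau,c\tau)$ have height $\gg_{r_0}\tau^{-2}$. With $\delta=c\tau/2$ and $\tau$ small in terms of $r_0$ and $\kappa$, we get $\NS(x,\delta,\delta^{-\kappa})=0$ for all $x\in B(r_0x_\tau,\delta)$. Since $\Gamma_S$ is dense, for every $k$ the set of $x$ for which this happens with some $\delta<1/k$ has dense interior. The intersection of these sets is residual.
\end{proof}

\subsection{General groups}

Assume the hypotheses of Theorem~\ref{th:general}, and put $\mathcal K=\prod_{p\in S}{\sf G}(\Z_p)$. Let $G_S=\mathcal K\mathcal A\mathcal K$ be the Cartan decomposition, where $\mathcal A$ is the product of the cocharacter lattices of maximal split tori, written additively. Let $W$ be the Weyl group. For $a\in\mathcal A$, let $1_a$ be the indicator function of $\mathcal Ka\mathcal K$ and $v(a)$ its measure. Decomposing the embedding into weight spaces shows that, up to $O(1)$, $\log\Hf(a)$ is a proper, convex, $W$-invariant and positively homogeneous function of $a$.

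The Satake transform $\omega\mapsto\widehat\omega$ identifies the compactly supported bi-$\mathcal K$-invariant functions on $G_S$ with the $W$-invariant Laurent polynomials $\sum_ac_at(a)$ in $t\in\Hom(\mathcal A,\mathbb C^\times)$. Put $|t|_a=\max_{w\in W}|t(wa)|$, which makes sense for $a\in\mathcal A\otimes\R$. We use three standard facts \cite{Ca,Mac}.
\begin{enumerate}
\item[(i)] Let $\mathcal C\subset\mathcal A\otimes\R$ be convex and $W$-invariant. Then $\omega$ is supported on $\mathcal K(\mathcal C\cap\mathcal A)\mathcal K$ if and only if all exponents of $\widehat\omega$ lie in $\mathcal C$.
\item[(ii)] By the Plancherel formula, $\|\omega\|_2$ is at most the maximum of $|\widehat\omega(t)|$ over unitary $t$.
\item[(iii)] $|\widehat{1_a}(t)|\le\widehat{1_a}(1)\,|t|_a\ll v(a)^{1/2+\vre}|t|_a$.
\end{enumerate}
These functions act by right convolution on the $\mathcal K$-invariant vectors of $L^2_0(\Gamma_S\backslash(G_\infty\times G_S))$, with compact joint spectrum. The mean ergodic theorem \cite[Theorem 4.2]{GGN13} states that on this spectrum
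\begin{equation}\label{eq:gap}
|\widehat{1_a}(t)|\ll v(a)^{1-1/\qS+\vre}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:general}]
In a bounded set, rational points of height $q$ are $\gg1/q$ apart. As $S$ is finite, it follows that $\aS\le d$. Hence $\kappa_S'\ge\qS-(\qS-2)/2\ge2$, and so $h\ge1/\delta$. Let $c$ be a small constant, and define $s\in(0,1]$ by
$$
h^{s(b+1)/2}=c/\delta.
$$
Let $\eta=u\delta$, and let $\phi$ be one of the functions $\phi_{x,\delta\pm\eta}$ and $\phi_{e,\eta}$. Put $F_\phi(g,y)=\sum_{r\in\Gamma_S}\phi(rg)1_{\mathcal K}(ry)$, and let $\mu_\phi$ be the spectral measure of its projection to $L^2_0$. We claim that
\begin{equation}\label{eq:moment}
\int|t|_a^s\,d\mu_\phi(t)\ll\|\phi\|_2^2\qquad\text{whenever }\Hf(a)\le h.
\end{equation}

Put $J=|W|!$, and choose $a'\in\mathcal A$ with $Ja'=sa/2+O(1)$. For $1\le j\le|W|$ define $\omega_j$ by
$$
\widehat{\omega_j}(t)=\Big(\sum_{w\in W}t(wa')^j\Big)^{J/j}.
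$$
By Newton's identities, on the spectrum we have
$$
|t|_a^{s/2}\ll|t|_{a'}^J\ll\max_j|\widehat{\omega_j}(t)|.
$$
By (ii), $\|\omega_j\|_2\ll1$. By (i), the height is $O(h^{s/2})$ on the support of $\omega_j$. Unfolding gives
$$
\|F_\phi*\omega_j\|^2=\sum_{r\in\Gamma_S}\int\phi(rg)\phi(g)\,dm_\infty(g)\int\omega_j(ry)\overline{\omega_j(y)}\,dm_S(y).
$$
A non-zero term has $\|r-1\|\ll\delta$ and $\Hf(r)\ll h^{s(b+1)/2}=c/\delta$, with implied constants independent of $c$. For small $c$ this forces $r=1$. Thus $\|F_\phi*\omega_j\|^2\ll\|\phi\|_2^2$, which proves \eqref{eq:moment}.

The geometric mean of (iii) and \eqref{eq:gap}, with weights $s$ and $1-s$, gives
$$
|\widehat{1_a}(t)|\ll v(a)^{1-\sigma+\vre}\,|t|_a^s,\qquad\sigma:=\frac1{\qS}+s\Big(\frac12-\frac1{\qS}\Big)\le\frac12.
$$
Take $\phi=\phi_{x,\delta\pm\eta}$ and $\psi=\phi_{e,\eta}$. By \eqref{eq:moment} and the Cauchy--Schwarz inequality,
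\begin{align*}
\sum_{r\in\Gamma_S}1_a(r)f_{x,\delta\pm\eta,\eta}(r)&=\langle F_\phi*1_a,F_\psi\rangle\\
&=v(a)+O\big(v(a)^{1-\sigma+\vre}(\delta\eta)^{-d/2}\big).
\end{align*}
The set $\{\Hf\le h\}$ is a union of $O(h^\vre)$ double cosets, each of measure at most $V_S(h)$. Summing over them, and using \eqref{eq:smooth} and $V_S(h)\gg h^{\aS-\vre}$, we obtain
$$
\mathcal D_S(x,\delta,h)\ll u+h^\vre u^{-d/2}\delta^{-d}h^{-\aS\sigma}.
$$
By the choice of $s$, we have $\delta^{-d}h^{-\aS\sigma}\asymp E$, where $E=(\delta^{\kappa_S'}h)^{-\aS/\qS}\le1$. Taking $u=\frac12E^{2/(d+2)}$ completes the proof.
\end{proof}

\begin{thebibliography}{GGN21}

\bibitem[AJ]{AJ} E. Assing and S. Jana, \emph{On the spectral aspect density hypothesis and application}, arXiv:2504.12150.

\bibitem[BGS]{BGS} T. Browning, F. Gundlach and W. Sawin, \emph{Counting matrices with given characteristic polynomial}, arXiv:2610.18226.

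\bibitem[Ca]{Ca} P. Cartier, \emph{Representations of $p$-adic groups: a survey}, Proc. Sympos. Pure Math. 33, Part 1 (1979), 111--155.

\bibitem[COU]{COU} L. Clozel, H. Oh and E. Ullmo, \emph{Hecke operators and equidistribution of Hecke points}, Invent. Math. 144 (2001), 327--351.

\bibitem[FGN]{FGN} M. Fraczyk, A. Gorodnik and A. Nevo, \emph{Automorphic density estimates and optimal Diophantine exponents}, preprint, 2024.

\bibitem[GGN13]{GGN13} A. Ghosh, A. Gorodnik and A. Nevo, \emph{Diophantine approximation and automorphic spectrum}, Int. Math. Res. Not. (2013), 5002--5058.

\bibitem[GGN21]{GGN21} A. Ghosh, A. Gorodnik and A. Nevo, \emph{Counting intrinsic Diophantine approximations in simple algebraic groups}, arXiv preprint, January 2021.

\bibitem[GN]{GN} A. Gorodnik and A. Nevo, \emph{Discrepancy of rational points in simple algebraic groups}, Compos. Math. 160 (2024).

\bibitem[Hab]{Hab} P. Habegger, \emph{Counting integral matrices with given cubic characteristic polynomial}, arXiv:2610.34973.

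\bibitem[HOS]{HOS} P. Habegger, A. Ostafe and I. E. Shparlinski, \emph{Integer matrices with a given characteristic polynomial and multiplicative dependence of matrices}, arXiv:2203.03880.

\bibitem[Har]{Har} G. Harman, \emph{Approximation of real matrices by integral matrices}, J. Number Theory 34 (1990), 63--81.

\bibitem[JZ]{JZ} H. Jacquet and D. Zagier, \emph{Eisenstein series and the Selberg trace formula II}, Trans. Amer. Math. Soc. 300 (1987), 1--48.

\bibitem[JK]{JK} S. Jana and A. Kamber, \emph{Optimal Diophantine exponents for $\SL(n)$}, arXiv:2211.05106.

\bibitem[KV]{KV} A. Kamber and P. P. Varj\'u, \emph{Lifting all elements in $\SL_n(\Z/q\Z)$}, arXiv:2310.10269.

\bibitem[LRS]{LRS} W. Luo, Z. Rudnick and P. Sarnak, \emph{On the generalized Ramanujan conjecture for $\GL(n)$}, Proc. Sympos. Pure Math. 66, Part 2 (1999), 301--310.

\bibitem[Mac]{Mac} I. G. Macdonald, \emph{Spherical functions on a group of $p$-adic type}, Ramanujan Institute, Madras, 1971.

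\bibitem[MW89]{MW89} C. M{\oe}glin and J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989), 605--674.

\bibitem[MW95]{MW95} C. M{\oe}glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge University Press, 1995.

\bibitem[Ro]{Ro} C. A. Rogers, \emph{Mean values over the space of lattices}, Acta Math. 94 (1955), 249--287.

\bibitem[Sar]{Sar} N. T. Sardari, \emph{Optimal strong approximation for quadratic forms}, Duke Math. J. 168 (2019), 1887--1927.

\bibitem[SX]{SX} P. Sarnak and X. Xue, \emph{Bounds for multiplicities of automorphic representations}, Duke Math. J. 64 (1991), 207--227.

\bibitem[Sch]{Sch} O. Schiffmann, \emph{Indecomposable vector bundles and stable Higgs bundles over smooth projective curves}, Ann. of Math. 183 (2016), 297--362.

\bibitem[Si]{Si} C. L. Siegel, \emph{A mean value theorem in geometry of numbers}, Ann. of Math. 46 (1945), 340--347.

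\bibitem[Yun]{Yun} Z. Yun, \emph{Orbital integrals and Dedekind zeta functions}, in: The legacy of Srinivasa Ramanujan, Ramanujan Math. Soc., 2013, 399--420.

\end{thebibliography}

\end{document}
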